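\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\jy}{\langle y\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Painlev\'e asymptotics to all orders]{Painlev\'e asymptotics to all orders \\ for non-integrable mKdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
We study the equation $u_t+u_{xxx}=g(u)_x$, where $g$ is a general defocusing nonlinearity with cubic leading term, for data that tend to a positive constant on the left and to zero on the right. The data may be arbitrarily large and the equation need not be close to an integrable one. We prove that the solution has a complete asymptotic expansion in powers of $t^{-1/3}$ and $\ln t$. It is valid in the Painlev\'e sector and, more generally, for $x\geq -t^{\theta}$ with any $\theta<1$. We compute the subleading term and find that the logarithms do occur: a quartic term in $g$ displaces the Painlev\'e II front by an explicit multiple of $\ln t$. We also show that, after a translation, any two solutions agree in the Painlev\'e sector up to $O(t^{-2})$.
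\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Riemann--Hilbert methods give very detailed information on the long-time behavior of integrable dispersive equations. A basic example is the defocusing modified Korteweg--de Vries (mKdV) equation
\begin{align}\label{mkdv}
u_t+u_{xxx}=(2u^3)_x
\end{align}
with Schwartz class data. Deift and Zhou \cite{DZ1993} proved that in the \emph{Painlev\'e sector} $|x|\leq Mt^{1/3}$ the solution is, to leading order, $(3t)^{-1/3}$ times a solution of the Painlev\'e II equation
\begin{align}\label{PII}
q''(y)=yq(y)+2q(y)^3,\qquad y:=x(3t)^{-1/3}.
\end{align}
Charlier and Lenells \cite{CL} showed that this is the first term of a complete expansion
\begin{align}\label{CLexp}
u(x,t)\sim\sum_{j=1}^\infty \frac{u_j(y)}{t^{j/3}},\qquad t\to\infty,
\end{align}
and computed $u_2$ and $u_3$ when $u_1$ vanishes. Their results were extended to the mKdV hierarchy in \cite{HZ}.

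In applications, (\ref{mkdv}) arises by truncating a nonlinearity at its leading term. It is therefore important to know how much of this picture survives for
\begin{align}\label{gkdv}
u_t+u_{xxx}=g(u)_x,\qquad g(u)=2u^3+\gamma u^4+O(u^5).
\end{align}
For small decaying data, the leading term can be obtained without integrability \cite{HN,GPR,HG}. Small perturbations of (\ref{mkdv}) are treated in \cite{CLT} by the perturbation theory of \cite{DZ2002}. The higher order terms in (\ref{CLexp}), however, come from the Taylor series of the reflection coefficient, and no inverse scattering transform is available for a general $g$. To our knowledge, an expansion to all orders in a Painlev\'e sector has not been established for any non-integrable equation.

In this paper, we establish such an expansion for general defocusing nonlinearities and arbitrarily large step-like data,
$$u(x,0)\to h>0\quad\text{as } x\to-\infty,\qquad u(x,0)\to0\quad\text{as } x\to+\infty.$$
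Such data generate a rarefaction wave, whose front lies in the Painlev\'e sector. The relevant solution $q$ of (\ref{PII}) is the Hastings--McLeod solution. In the notation of \cite{CL}, it corresponds to the endpoint $|s|=1$ of the range $|s|<1$ considered there.

Our first result (Theorem \ref{th1}) is that
$$u(x,t)\sim\frac{q(y)}{(3t)^{1/3}}+\sum_{j=2}^\infty\frac{u_j(y,\ln t)}{t^{j/3}},\qquad t\to\infty,$$
where each $u_j$ is a polynomial in $\ln t$ whose coefficients are smooth functions of $y$. The expansion holds not only in the Painlev\'e sector but uniformly for $x\geq-t^\theta$, for every $\theta<1$.

Our second result (Theorem \ref{th2}) determines $u_2$. It shows that an expansion in pure powers, as in (\ref{CLexp}), is false for every solution as soon as $\gamma\neq0$. In fact, the front is located at
$$x=-\frac{2}{3}\kappa\gamma\ln t+O(1),\qquad \kappa:=\int_\R q(y)^4e^{-2\int_y^\infty q}\,dy>0.$$
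This is reminiscent of Bramson's logarithmic delay of reaction-diffusion fronts \cite{Bramson}.

Our third result (Theorem \ref{th3}) describes how the expansion depends on the data. The data enter only at the orders $t^{-2/3},t^{-4/3},t^{-2},\dots$, through one new constant at each of these orders. The first two constants are translations in space and time. Modulo translations, the solution in the Painlev\'e sector is thus universal up to $O(t^{-2})$.

The proofs rest on two observations. The first is a monotonicity formula with no smallness condition. In its simplest form it says that if $u$ and $U$ solve (\ref{mkdv}), $U$ is positive and decreasing, and boundary terms vanish, then
$$\frac{d}{dt}\int_\R\frac{(u-U)^2}{U}dx=3\int_\R U_x\bigg\{\Big(\partial_x\frac{u}{U}\Big)^2+\frac{(u^2-U^2)^2}{U^2}\bigg\}dx\leq0.$$
The left-hand integral is invariant under the mKdV scaling, and a suitable change of weight yields a similar formula for every defocusing $g$. The second observation is that the mKdV recursion operator \cite{Olver}, evaluated at $q$, acts as a raising operator for the linearized equation and has a range of codimension one. Repeated division by this operator takes the place of the Taylor expansion of the reflection coefficient.

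The analysis of step-like data goes back to Gurevich and Pitaevskii \cite{GP}. Formal results can be found in \cite{LN} and, for non-integrable equations, in \cite{El}. For integrable equations, rarefaction waves are analyzed rigorously in \cite{AELT,XZ,WW}, and the first correction at their edges is found in \cite{FWZ} when both backgrounds are nonzero. For equations with viscosity, see \cite{EHK} and the references there. We borrow several tools: relative entropy \cite{Dafermos} and its weighted forms \cite{MN,KV}, Kato's smoothing estimates \cite{Kato}, the Modica--Mortola inequality \cite{MM}, the combination of an entropy with similarity variables \cite{GW}, and the standard device of detecting power-logarithmic expansions with polynomials in the dilation vector field \cite{Melrose}.

Section \ref{mainsec} contains the statements of the theorems and Section \ref{entropysec} the basic identity. In Section \ref{convsec} we show that the solution converges to the Painlev\'e profile, and in Section \ref{allsec} we prove the theorems. The linearized model problem is solved in Appendix \ref{modelapp}. Existence and smoothing are treated in Appendix \ref{existapp}.

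\section{Main results}\label{mainsec}
Throughout the paper, $g\in C^\infty(\R)$ is real-valued, each derivative of $g$ grows at most polynomially, and
\begin{align}\label{gassump}
\begin{cases}
g(u)=2u^3+\gamma u^4+O(u^5), & u\to0,\\
ug''(u)>0, & u\neq0,\\
g'(u)\to+\infty, & |u|\to\infty.
\end{cases}
\end{align}
An example is $g(u)=2u^3+\gamma u^4+g_5u^5$ with $20g_5>3\gamma^2$. We call a real-valued $u_0\in C^\infty(\R)$ \emph{admissible} if there is an $h>0$ such that $u_0-h\in H^k(-\infty,0)$ for all $k$, and if all derivatives of $u_0$ of order $\geq 0$ decay faster than any power as $x\to+\infty$. Admissible data generate a unique global solution of (\ref{gkdv}), see Lemma \ref{existlemma}.

Let $q$ be the Hastings--McLeod solution of (\ref{PII}), see Appendix \ref{modelapp}, and set $Q(y)=\int_y^\infty q$ and $x_\pm=\max(\pm x,0)$. Let $\cP$ be the space of smooth functions $f(y)$ such that each $f^{(j)}$, $j\geq0$, grows at most polynomially as $y\to-\infty$ and decays faster than any power as $y\to+\infty$. On $\cP$ we define $\partial^{-1}f=-\int_y^\infty f$ and
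\begin{align}\label{ARl}
Af=-f'''+\big((y+6q^2)f\big)',\quad \cR f=f''-4q^2f-4q'\partial^{-1}(qf),\quad \ell(f)=\int_\R e^{-2Q}\partial^{-1}f\,dy.
\end{align}

\begin{theorem}\label{th1}
Let $u$ be the solution of (\ref{gkdv}) with admissible data $u_0$. Then, as $t\to\infty$,
\begin{align}\label{mainexp}
u(x,t)=\sum_{j=1}^N\frac{u_j(y,\ln t)}{t^{j/3}}+O\bigg(t^\delta\Big(\frac{t^{1/3}+x_-}{t}\Big)^{\frac{N+1}{2}}\bigg),\qquad x\geq-t^\theta,
\end{align}
where $y=x(3t)^{-1/3}$ and
\begin{itemize}
\item The error term is uniform in $x$ for any fixed $N\geq1$, $\theta<1$, and $\delta>0$.
\item Each $u_j$ is a polynomial in $\ln t$. Its coefficients belong to $\cP$ and are $O(|y|^{j/2+\delta})$ as $y\to-\infty$ for every $\delta>0$.
\item The leading coefficient is $u_1=3^{-1/3}q(y)$.
\item For $x\geq-Mt^{1/3}$ with $M$ fixed, the error is $O(t^{-(N+1)/3}(\ln t)^d)$, where $d\geq0$ is the degree of $u_{N+1}$. In this region the expansion may be differentiated termwise any number of times.
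\end{itemize}
\end{theorem}

\begin{theorem}\label{th2}
There is a constant $x_0\in\R$, depending on $u_0$, such that
\begin{align}\label{u2}
u_2(y,\ln t)=3^{-2/3}\bigg\{\Big(\frac23\kappa\gamma\ln t+x_0\Big)q'(y)+\gamma f_*(y)\bigg\},\qquad \kappa=\int_\R q^4e^{-2Q}dy.
\end{align}
Here $f_*$ is the unique function in $\cP$ with $(A+1)f_*=2\kappa q'-(q^4)'$ and $\ell(f_*)=0$. In particular, the point $x(t)$ of the Painlev\'e sector at which $u=(3t)^{-1/3}q(0)$ is unique for large $t$, and $x(t)+\frac23\kappa\gamma\ln t$ has a finite limit as $t\to\infty$.
\end{theorem}

\begin{theorem}\label{th3}
Let $u$ and $u^*$ be two solutions of (\ref{gkdv}) with admissible data, possibly with different values of $h$. For any $M>0$, the following hold uniformly for $x\geq-Mt^{1/3}$ as $t\to\infty$.
\begin{enumerate}[$(a)$]
\item Either $u-u^*=O(t^{-N})$ for all $N$, or there are an integer $n\geq0$ and a constant $a\neq0$ such that
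$$u(x,t)-u^*(x,t)=\frac{a\,(\cR^nq')(y)+o(1)}{t^{(2n+2)/3}}.$$
\item There are $x_1,t_1\in\R$ such that $u(x,t)-u^*(x+x_1,t+t_1)=O(t^{-2})$.
\end{enumerate}
\end{theorem}

\begin{remark}[Hierarchy of differential equations]\upshape
Let $\tau=\frac13\ln(3t)$ and write $u_{j+1}=3^{-(j+1)/3}w_j(y,\tau)$, so that $w_0=q$. Let $g_k$ be the Taylor coefficients of $g$. Substitution into (\ref{gkdv}) gives
\begin{align}\label{hierarchy}
(\partial_\tau-j-A)w_j=\partial_yH_j,\qquad j\geq1,
\end{align}
where $H_j$ is the sum of all products $g_kw_{j_1}\cdots w_{j_k}$ with $j_1+\dots+j_k=j+3-k$ and all $j_i<j$. For example,
$$H_1=\gamma q^4,\qquad H_2=6qw_1^2+4\gamma q^3w_1+g_5q^5.$$
It follows from Lemma \ref{modellemma} that the eigenvalues of $A$ on $\cP$ are $-1,-3,-5,\dots$, with eigenfunctions $\cR^nq'$. The logarithms and the free constants both originate in the resonances at odd $j$.
\end{remark}

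\begin{remark}[Scope]\upshape
The case $h<0$ reduces to $h>0$ by $u\mapsto-u$. On the whole line, we prove that $u$ stays at bounded $L^2$ distance from the rarefaction wave (Lemma \ref{boundlemma}), but we give no expansion where $x/t$ is negative and of order one. The step is essential for our method: we do not obtain an analog of Theorem \ref{th1} for data that decay at both ends.
\end{remark}

\section{Relative entropy}\label{entropysec}
We introduce similarity variables by
$$\eps=(3t)^{-1/3}=e^{-\tau},\qquad y=\eps x,\qquad u(x,t)=\eps v(y,\tau).$$
Then $d\tau=\eps^3dt$, and (\ref{gkdv}) becomes
\begin{align}\label{veq}
v_\tau=\big(yv+g_\eps(v)-v_{yy}\big)_y,\qquad g_\eps(v):=\eps^{-3}g(\eps v).
\end{align}
As $\eps\to0$, we have $g_\eps(v)\to2v^3$. The function $q$ is a stationary solution of the limiting equation, and $A$ is the linearization at $q$. The difference $w:=v-q$ satisfies
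\begin{align}\label{weq}
w_\tau-Aw=\big(6qw^2+2w^3+g_\eps(v)-2v^3\big)_y.
\end{align}
Our comparisons of $u$ with approximate solutions all start from the next identity.

\begin{lemma}[Entropy identity]\label{identitylemma}
Let $u$ be a smooth solution of (\ref{gkdv}), and let $U$ and $W>0$ be smooth functions of $(x,t)$. Set $F=U_t+U_{xxx}-g(U)_x$ and $\eta=(u-U)/W$. Then
\begin{align}\label{identity}
\partial_t(W\eta^2)=3W_x\eta_x^2-(W_t+W_{xxx})\eta^2+\frac{\cN}{W^2}-2F\eta+\partial_x\Big(J+\frac{2I}{W}\Big),
\end{align}
where
\begin{align*}
&\cN=2\int_0^{u-U}\Big\{W_x\,r\,g'(U+r)+WU_x\big(g'(U+r)-g'(U)\big)\Big\}dr,\\
&J=W\eta_x^2-2W\eta\eta_{xx}-4W_x\eta\eta_x-W_{xx}\eta^2,\qquad I=\int_0^{u-U}r\,g'(U+r)dr.
\end{align*}
\end{lemma}
\begin{proof}
The function $z=u-U=W\eta$ satisfies $z_t=-z_{xxx}+(g(u)-g(U))_x-F$, and $\partial_t(W\eta^2)=2\eta z_t-W_t\eta^2$. Direct differentiation gives
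\begin{align}\label{Jidentity}
-2\eta(W\eta)_{xxx}&=3W_x\eta_x^2-W_{xxx}\eta^2+J_x,\\ \nonumber
z\big(g(u)-g(U)\big)_x&=I_x+U_x\big(g(u)-g(U)-g'(U)z\big).
\end{align}
Since $I_x/W=(I/W)_x+W_xI/W^2$, the lemma follows.
\end{proof}

\subsection{Notation}
The letters $c,C$ denote positive constants that may depend on the solution and vary from line to line, and $f_1\asymp f_2$ means $cf_2\leq f_1\leq Cf_2$. We write $\jy=(1+y^2)^{1/2}$ and $\omega(y)=\langle y_-\rangle^{1/2}$. For integers $m,n\geq3$, we fix a smooth weight $\phi_{m,n}>0$ with $\phi_{m,n}'>0$ which equals $|y|^{-m}$ for $y\leq-2$ and $y^n$ for $y\geq2$.

For $\alpha\geq0$, we let $\cO_\alpha$ be the space of smooth functions $f(y,\tau)$, defined for $y\in\R$ and large $\tau$, with the following property: for all $j,k,n$ and $\delta>0$, there is an $m$ such that
$$e^{(\alpha-\delta)\tau}\phi_{m,n}\,\partial_y^j\partial_\tau^kf\quad\text{is bounded.}$$
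Clearly $\cO_\alpha\cO_\beta\subset\cO_{\alpha+\beta}$. We will use the following criterion: \emph{if $f\in\cO_0$ and for each $\delta>0$ there is an $m$ such that}
\begin{align}\label{criterion}
\int_\R f(y,\tau)^2\jy^{-m}dy=O(e^{-2(\alpha-\delta)\tau}),
\end{align}
\emph{then $f\in\cO_\alpha$.} Indeed, on each unit square in the $(y,\tau)$-plane, the Gagliardo--Nirenberg inequality bounds a given derivative of $f$ by $C\|f\|_{L^2}^{1-\vartheta}\|f\|_{H^k}^\vartheta$, where $\vartheta>0$ is as small as we like if $k$ is large. The second factor supplies the rapid decay as $y\to+\infty$.

Finally, $\cP^\mu$ denotes the set of $f\in\cP$ such that $f^{(k)}(y)=O(|y|^{\mu-k+\delta})$ as $y\to-\infty$ for all $k\geq0$ and $\delta>0$. Thus $q\in\cP^{1/2}$.

\section{Convergence to the Painlev\'e profile}\label{convsec}
\subsection{The functions $U$ and $W$}
By (\ref{gassump}), the map $u\mapsto u\sqrt{g'(u)/(6u^2)}$ is an increasing diffeomorphism of $\R$. Its inverse $\Phi$ satisfies
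$$g'(\Phi(s))=6s^2,\qquad\Phi(s)=s+O(s^2).$$
Define
$$\bar u(s)=\frac{\int_{-1}^1\Phi(sr)(1-r^2)\Phi'(sr)dr}{\int_{-1}^1(1-r^2)\Phi'(sr)dr}.$$
This is a smooth even function, $\bar u(s)=O(s^2)$, and $\Phi(-s)<\bar u(s)<\Phi(s)$ for $s>0$. Hence
$$\Lambda(s):=s\exp\int_0^s\Big(\frac{\Phi'(r)}{\Phi(r)-\bar u(r)}-\frac1r\Big)dr$$
is smooth on $[0,\infty)$ and satisfies
\begin{align}\label{Lambda}
\Lambda(s)=s+O(s^2),\qquad\Lambda'>0,\qquad\Lambda\Phi'=(\Phi-\bar u)\Lambda'.
\end{align}
If $g$ is odd, then $\bar u=0$ and $\Lambda=\Phi$. The choice of $\bar u$ ensures that
\begin{align}\label{Ddef}
D(u,s):=2\int_{\Phi(s)}^u(r-\bar u(s))\big(g'(r)-6s^2\big)dr\geq0,\qquad u\in\R,\ s>0.
\end{align}
Indeed, $\partial_uD$ has the signs $-,+,-,+$ on the four intervals separated by $\Phi(-s)$, $\bar u(s)$, and $\Phi(s)$. So $D(\cdot,s)$ attains its minimum at $\Phi(s)$ or at $\Phi(-s)$. It vanishes at the first point trivially, and at the second by the definition of $\bar u$.

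Define $\sigma>0$ by $\Phi(\sigma)=h$. Fix a smooth function $\zeta_0\geq0$ with $\zeta_0(y)=0$ for $y\leq0$ and $\zeta_0(y)=y^{-2}$ for $y\geq1$. Fix also a smooth nondecreasing function $\rho$ with $\rho(r)=0$ for $r\leq0$ and $\rho(r)=r$ for $r\geq1$. We set
\begin{align}\label{UW}
p=q(y)+\eps^{1/2}\zeta_0(y),\qquad s(x,t)=\sigma-\eps^2\rho\Big(\frac{\sigma-\eps p}{\eps^2}\Big),\qquad U=\Phi(s),\qquad W=\Lambda(s).
\end{align}
Thus $s=\eps p$ where $\eps p\leq\sigma-\eps^2$, and $s=\sigma$ where $\eps p\geq\sigma$. For large $t$, we have $p_y<0$. Hence $0<s\leq\sigma$, $W_x\leq0$, and $U\asymp W\asymp s$. Let $\cL=\partial_t+\partial_x^3-6s^2\partial_x$. Since $g'(U)=6s^2$, the residual in Lemma \ref{identitylemma} is $F=\cL U$. We also put $F_1=\cL W$.

\begin{lemma}\label{residuallemma}
There is a $Y\geq1$ such that, for all large $t$,
\begin{enumerate}[$(a)$]
\item $\|F_1/W\|_{L^\infty(y\leq Y)}+\|F/\sqrt{W}\|_{L^2(y\leq Y;\,dx)}\leq C\eps^{7/2}$,
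\item $F\asymp F_1\asymp\eps^{9/2}y^{-2}$ for $y\geq Y$. In particular, $F_1>0$ there.
\end{enumerate}
\end{lemma}
\begin{proof}
For $H\in\{\Phi,\Lambda\}$, we have
$$\cL H(s)=H'(s)\cL s+3H''(s)s_xs_{xx}+H'''(s)s_x^3.$$
This vanishes where $\eps p>\sigma$. Where $\eps p\leq\sigma-\eps^2$, equation (\ref{PII}) gives
$$\cL s=\eps^{9/2}\Big(\zeta_0'''-(y\zeta_0)'-\tfrac12\zeta_0\Big)-2\eps^4(p^3-q^3)_y.$$
The right-hand side is zero for $y\leq0$, is $O(\eps^{9/2})$ for $0\leq y\leq1$, and equals $\eps^{9/2}y^{-2}(\frac12+O(y^{-3}))$ for $y\geq1$. In the same region, (\ref{qasymp}) shows that $s_xs_{xx}$ and $s_x^3$ are $O(\eps^5\jy^{-3/2})$ for $y\leq1$ and $O(\eps^5y^{-7})$ for $y\geq1$. This proves $(b)$ for a large fixed $Y$. It also shows that $F$ and $F_1$ are $O(\eps^{9/2}\jy^{-3/2})$ in the part of this region where $y\leq Y$. Since $W\geq c\eps$ for $y\leq Y$ and $dx=dy/\eps$, this part obeys the bound in $(a)$.

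It remains to consider the layer $\sigma-\eps^2\leq\eps p\leq\sigma$. There $p=q$ and $y\asymp-\eps^{-2}$, so $S:=\eps q$ solves (\ref{mkdv}) and satisfies $\partial_x^jS=O(\eps^{3j})$ and $|S_x|\asymp\eps^3$. Thus the layer has length $O(\eps^{-1})$ in $x$. In it, $\partial_x^js=O(\eps^{2+j})$ for $j=1,2,3$, and
$$s_t-6s^2s_x=6(S^2-s^2)s_x+O(\eps^5)=O(\eps^5).$$
Hence $F$ and $F_1$ are $O(\eps^5)$ in the layer, while $W\asymp1$. This completes the proof of $(a)$.
\end{proof}

\subsection{The entropy bound}
Let $u^R(x,t)\geq0$ be the rarefaction wave, defined by $g'(u^R)=\min(x_-/t,g'(h))$.

\begin{lemma}\label{boundlemma}
Every solution with admissible data has the following properties.
\begin{enumerate}[$(a)$]
\item $\sup_{t\geq1}\|u(\cdot,t)-u^R(\cdot,t)\|_{L^2(\R)}<\infty$.
\item For all $j,k,n$, there is an $m$ such that $\phi_{m,n}\partial_y^j\partial_\tau^kv$ is bounded for $\tau\geq0$.
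\item For all $b\in(0,2)$ and $\delta>0$, the following set has finite Lebesgue measure:
$$\Sigma(b,\delta)=\big\{\tau\geq0\;\big|\;|v(y,\tau)-q(y)|>\delta\omega(y)\text{ for some }y\geq-2\eps^{-b}\big\}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
We apply Lemma \ref{identitylemma} with the functions (\ref{UW}). By (\ref{Lambda}), $WU_x=(U-\bar u)W_x$, and therefore
$$\cN-g'(U)W_x(u-U)^2=W_xD(u,s).$$
Moreover, $W_t+W_{xxx}=F_1+g'(U)W_x$. Define
$$E(t)=\int_\R W\eta^2dx,\qquad\cD(t)=\int_\R|W_x|\Big(3\eta_x^2+\frac{D(u,s)}{W^2}\Big)dx\geq0.$$
For fixed $t$, the functions $U=h$ and $W$ are constant near $-\infty$, whereas $U\asymp W\asymp x^{-2}$ near $+\infty$. By Lemma \ref{existlemma}, $E$ is finite and the flux in (\ref{identity}) vanishes at $\pm\infty$. Hence
$$E'+\cD=-\int_\R(F_1\eta^2+2F\eta)dx.$$
By Lemma \ref{residuallemma}$(a)$, the region $y\leq Y$ contributes at most $C\eps^{7/2}(E+\sqrt E)$ to the right-hand side. For $y\geq Y$, we have $-(F_1\eta^2+2F\eta)\leq F^2/F_1$, whose integral is $O(\eps^{7/2})$ by Lemma \ref{residuallemma}$(b)$. So $E'+\cD\leq Ct^{-7/6}(1+E)$, and for some large $T$,
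\begin{align}\label{Ebound}
\sup_{t\geq T}E(t)<\infty,\qquad\int_T^\infty\cD(t)dt<\infty.
\end{align}

Since $W$ is bounded, so is $\|u-U\|_{L^2}$. Also, $u^R=\Phi(\min(\sigma,\eps\sqrt{y_-/2}))$, so (\ref{qasymp}) gives $\|U-u^R\|_{L^2}=O(\eps^{1/2})$. This proves $(a)$.

Let $\hat U=U/\eps$ and $\hat W=W/\eps$. Then
$$E=\int_\R\hat W\eta^2dy=\int_\R\frac{(v-\hat U)^2}{\hat W}dy,\qquad\hat U+\hat W\leq C\omega\langle y_+\rangle^{-2}.$$
Thus $\int v^2\langle y_-\rangle^{-3}dy$ is bounded in $\tau$, and $(b)$ follows from Lemma \ref{smoothlemma}.

To prove $(c)$, use $(b)$ to choose $Y_1>0$ with $|v-q|\leq\delta$ for $y\geq Y_1$, and let $\cI=[-2\eps^{-b},Y_1]$. In the rest of the proof, constants may depend on $Y_1$. Uniformly on $\cI$, as $\tau\to\infty$,
$$s=\eps p\to0,\qquad\hat W\asymp\omega,\qquad|\hat W_y|\asymp\omega^{-1},\qquad\hat U-q=o(\omega).$$
For $|\eta|\leq1/2$ and small $s$, we have
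$$\partial_\eta\frac{D(U+W\eta,s)}{W^4}=12\eta\big(1+\eta+O(s)\big)\big(2+\eta+O(s)\big),$$
so that $D\geq W^4\eta^2$. With $\cI'=\cI\cap\{|\eta|\leq1/2\}$, it follows that
\begin{align}\label{modica}
\eps^{-3}\cD\geq\int_{\cI'}|\hat W_y|\big(\eta_y^2+\hat W^2\eta^2\big)dy\geq c\int_{\cI'}|\eta\eta_y|dy.
\end{align}
Since $E$ is bounded and $\int_\cI\hat Wdy\to\infty$, we have $\min_\cI|\eta|\to0$. On the other hand, there is a $\delta'\in(0,1/2)$ such that $\max_\cI|\eta|\geq\delta'$ for all large $\tau\in\Sigma(b,\delta)$. For such $\tau$, the function $|\eta|$ crosses the interval $[\delta'/2,\delta']$, and (\ref{modica}) gives $\eps^{-3}\cD\geq c\delta'^2$. As $\eps^{-3}\cD\,d\tau=\cD\,dt$, assertion $(c)$ follows from (\ref{Ebound}).
\end{proof}

\subsection{A weighted estimate}
Fix $b\in(0,2)$. Let $\chi=\chi_0(\eps^by)$, where $\chi_0:\R\to[0,1]$ is smooth, vanishes on $(-\infty,-2]$, and equals $1$ on $[-1,\infty)$. We compare $v$ with functions $\tilde v\in\cO_0$ such that
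\begin{align}\label{vtilde}
\lim_{\tau\to\infty}\ \sup_{y\geq-2\eps^{-b}}\frac{\jy^k}{\omega(y)}|\partial_y^k(\tilde v-q)|=0,\qquad k=0,1,2.
\end{align}
Let $P=P_m$ be the weight of Lemma \ref{weightlemma}, and set
$$z=v-\tilde v,\qquad X(\tau)=\int_\R\frac{\chi z^2}{P}dy,\qquad\tilde F=\tilde v_\tau-\big(y\tilde v+g_\eps(\tilde v)-\tilde v_{yy}\big)_y.$$

\begin{lemma}\label{Xlemma}
There is a $C_0>0$, independent of $m$ and $\tilde v$, with the following property. For every $m\geq1$, every $\tilde v$ as above, and every $\delta>0$, there are a constant $C$ and a set $\Sigma$ of finite measure such that, for large $\tau$,
\begin{align}\label{Xineq}
X'\leq\int_\R\frac{AP}{P}\,\frac{\chi z^2}{P}dy+(\delta+C1_\Sigma)X+C\int_\R\frac{\chi\tilde F^2}{P}dy+C\eps^{bm-C_0}.
\end{align}
\end{lemma}
\begin{proof}
We use Lemma \ref{identitylemma} with $U=\eps\tilde v$ and $W=\eps P(y)$, multiply by $\chi$, and integrate. The terms in which $\chi$ is differentiated are supported where $y\asymp-\eps^{-b}$. By Lemma \ref{boundlemma}$(b)$ and (\ref{vtilde}), each of them is at most $C/P$ times a power of $|y|$ that does not depend on $m$ or $\tilde v$. So they contribute $O(\eps^{bm-C_0})$. Since $P'<0$ and $W_t+W_{xxx}=\eps^4(P'''-(yP)')$, we obtain
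\begin{align}\label{X1}
X'\leq\int_\R\frac{\chi}{P^2}\Big\{\big((yP)'-P'''\big)z^2+\tilde\cN-2P\tilde Fz\Big\}dy+C\eps^{bm-C_0},
\end{align}
where $\tilde\cN=2\int_0^z\nu(r)dr$ and
$$\nu(r)=P'r\,g_\eps'(\tilde v+r)+P\tilde v_y\big(g_\eps'(\tilde v+r)-g_\eps'(\tilde v)\big).$$
On the support of $\chi$, we have $|P'|\leq CP\omega^{-2}$, $|\tilde v|\leq C\omega$, $|\tilde v_y|\leq C\omega^{-1}$, and $\eps\omega\to0$ uniformly.

Let $\delta_1\in(0,1)$ and $\Sigma=\Sigma(b,\delta_1)$. If $\tau\notin\Sigma$ is large, then $|z|\leq2\delta_1\omega$ on the support of $\chi$. For $|r|\leq2\delta_1\omega$, we have $g_\eps'(\tilde v+r)=6q^2+O(\delta_1\omega^2)$ and $g_\eps''(\tilde v+r)=12q+O(\delta_1\omega)$. Together with (\ref{vtilde}), this gives
\begin{align}\label{Ngood}
\tilde\cN\leq(6q^2P)'z^2+C\delta_1Pz^2,\qquad\tau\notin\Sigma,
\end{align}
with $C$ independent of $\delta_1$.

We claim that for all large $\tau$,
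\begin{align}\label{Nbad}
\tilde\cN\leq CPz^2.
\end{align}
For any fixed $K$, we have $|\nu(r)|\leq C_KP|r|$ when $|r|\leq K\omega$. This proves (\ref{Nbad}) for $y\geq0$, where $z$ is bounded. For $y\leq0$, we have $-P'\geq cP\omega^{-2}$. So if $K$ is large and $|r|\geq K\omega$, then $P'r+P\tilde v_y$ and $r$ have opposite signs. Since $g_\eps'\geq0$, we infer that
$$\nu(r)\operatorname{sgn}r\leq P|\tilde v_y|g_\eps'(\tilde v)\leq CP\omega\leq CP|r|,$$
and (\ref{Nbad}) follows.

Finally, $(yP)'-P'''+(6q^2P)'=AP$ and $|(q^2P)'|\leq CP$. We insert (\ref{Ngood}) and (\ref{Nbad}) into (\ref{X1}), take $\delta_1$ small, and use $2|\tilde Fz|\leq\frac\delta2z^2+\frac2\delta\tilde F^2$ to obtain (\ref{Xineq}).
\end{proof}

\begin{lemma}\label{ratelemma}
There is an $\alpha\in(0,1]$ such that $w=v-q\in\cO_\alpha$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{Xlemma} with $b=1$, $\tilde v=q$, and $m$ large. On the support of $\chi$, we have $|\tilde F|\leq C\eps q^3|q'|$, so $\int\chi\tilde F^2/P\,dy\leq C\eps^2$. Since $AP\leq-cP$, a small $\delta$ yields
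$$X'\leq(-c/2+C1_\Sigma)X+C\eps^2.$$
As $\Sigma$ has finite measure, $X$ decays exponentially in $\tau$. By Lemma \ref{boundlemma}$(b)$, we have $w\in\cO_0$, and $\int(1-\chi)w^2/P\,dy=O(\eps)$ if $m$ is large. The lemma now follows from the criterion (\ref{criterion}).
\end{proof}

\section{Asymptotics to all orders}\label{allsec}
\subsection{The Painlev\'e sector}
Let $\cE\subset\cO_1$ be the linear span of the functions $e^{-j\tau}\tau^lf(y)$, where $j\geq1$ and $l\geq0$ are integers and $f\in\cP$.

\begin{lemma}\label{phglemma}
We have $w\in\cE+\cO_\beta$ for every $\beta>0$.
\end{lemma}
\begin{proof}
We first note that, for every integer $j\geq1$,
\begin{align}\label{ODEfact}
f\in\cO_0\ \text{ and }\ (\partial_\tau+j)f\in\cE+\cO_\beta\quad\Longrightarrow\quad f\in\cE+\cO_\beta.
\end{align}
Indeed, $\partial_\tau+j$ maps $\cE$ onto itself, so we may assume that $(\partial_\tau+j)f=r\in\cO_\beta$. If $j\geq\beta$, integration from a fixed time gives $f\in\cO_\beta$. If $j<\beta$, then
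$$f=e^{-j\tau}f_0(y)-\int_\tau^\infty e^{j(\tau'-\tau)}r(y,\tau')d\tau'$$
with $f_0\in\cP$, and the integral lies in $\cO_\beta$.

By Lemma \ref{ratelemma}, the assertion holds for $\beta=\alpha$. Suppose it holds for some $\beta\geq\alpha$. Then $qw^2$ and $w^3$ belong to $\cE+\cO_{\beta+\alpha}$. By Taylor's formula,
\begin{align}\label{taylor}
g_\eps(v)-2v^3=\sum_{k=4}^{K-1}g_k\eps^{k-3}v^k+\eps^{K-3}v^K\tilde g_K(\eps v),
\end{align}
where $\tilde g_K$ is smooth with polynomially bounded derivatives. The sum lies in $\cE+\cO_{\beta+1}$, and the last term lies in $\cO_{K-3}$ by Lemma \ref{boundlemma}$(b)$. Taking $K$ large, we see that the right-hand side of (\ref{weq}) has the form $f_1+f_2$ with $f_1\in\cE$ and $f_2\in\cO_{\beta+\alpha}$.

Choose a finite product $\Pi$ of operators $\partial_\tau+j$, $j\geq1$, such that $\Pi f_1=0$. Since $\Pi$ commutes with $A$,
$$(\partial_\tau-A)\Pi w=\Pi f_2\in\cO_{\beta+\alpha}.$$
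Lemma \ref{modellemma} yields $\Pi w\in\cE+\cO_{\beta+\alpha}$. Removing the factors of $\Pi$ one at a time by (\ref{ODEfact}), we find $w\in\cE+\cO_{\beta+\alpha}$. The lemma follows by induction.
\end{proof}

If $f$ is a nonzero polynomial in $\tau$ with coefficients in $\cP$, then $e^{-j\tau}f\notin\cO_\beta$ for $\beta>j$. So Lemma \ref{phglemma} determines unique polynomials $w_j(y,\tau)=\sum_l\tau^lw_{jl}(y)$, $w_{jl}\in\cP$, such that
\begin{align}\label{vN}
v-v_N\in\cO_{N+1}\quad\text{for all }N\geq0,\qquad v_N:=q+\sum_{j=1}^N\eps^jw_j.
\end{align}
Substitution into (\ref{veq}) shows that they satisfy (\ref{hierarchy}). Since $u=\eps v$, the third and fourth items of Theorem \ref{th1} follow, with $u_{j+1}=3^{-(j+1)/3}w_j$.

\subsection{The region $x\geq-t^\theta$}
We claim that
\begin{align}\label{wjgrowth}
w_{jl}\in\cP^{(j+1)/2}\quad\text{for all }j,l.
\end{align}
This holds for $w_0=q$. If it holds for all indices less than $j$, then the coefficients $H_{jl}$ of $\tau^l$ in $H_j$ lie in $\cP^{(j+3)/2}$. By (\ref{hierarchy}),
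$$(A+j)w_{jl}=(l+1)w_{j,l+1}-H_{jl}'.$$
So (\ref{wjgrowth}) follows from Lemma \ref{growthlemma} by descending induction on $l$. This proves the second item of Theorem \ref{th1}.

Given $\theta<1$, choose $0<a<b<2$ with $a>3\theta-1$. For large $t$, the region $x\geq-t^\theta$ is contained in $y\geq-\eps^{-a}$. By (\ref{wjgrowth}), for all $j\geq 1$, $k\geq0$, and $\delta>0$,
\begin{align}\label{termbound}
|\eps^j\partial_y^kw_j|\leq C\eps^{-\delta}(\eps\omega)^j\,\omega\jy^{-k},\qquad y\geq-2\eps^{-b},
\end{align}
and $\eps\omega\leq C\eps^{1-b/2}$ in this region. Hence $\tilde v=v_N$ satisfies (\ref{vtilde}).

We estimate the residual $\tilde F$ of $v_N$. By (\ref{hierarchy}) and (\ref{taylor}) with $K=N+4$, it is the sum of $-\partial_y(\eps^{N+1}v_N^{N+4}\tilde g_{N+4}(\eps v_N))$ and finitely many terms $\eps^j\tau^lf(y)$ with $j\geq N+1$ and $f\in\cP^{(j+1)/2}$. Consequently,
$$|\tilde F|\leq C\eps^N\omega^{N+2}\langle y_+\rangle^{-2},\qquad y\geq-2\eps^{-b}.$$
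We now take $m=N+4$. Then $\int\chi\tilde F^2/P\,dy\leq C\eps^{2N}$. By Lemma \ref{weightlemma}, $AP\leq0$ everywhere and $AP\leq-2mP$ on some half-line $y\leq-Y_2$. By (\ref{vN}), $\int_{-Y_2}^\infty z^2/P\,dy\leq C\eps^{2N}$. Lemma \ref{Xlemma} with $\delta=1$ therefore gives
$$X'\leq(-2m+1+C1_\Sigma)X+C\eps^{bN-C_0}.$$
Since $2m-1>bN$, it follows that $X\leq C\eps^{bN-C_0}$. For $y\geq-\eps^{-a}$, we have $\chi=1$ and $P\leq C\eps^{-am}$, so
$$\int_{-\eps^{-a}}^\infty(v-v_N)^2dy\leq C\eps^{(b-a)N-C_0-8}.$$
On the same half-line, Lemma \ref{boundlemma}$(b)$ and (\ref{termbound}) give $|\partial_y(v-v_N)|\leq C\eps^{-C_1}$ with $C_1$ independent of $N$. The inequality $\|z\|_{L^\infty}^3\leq C\|z\|_{L^2}^2\|z_y\|_{L^\infty}$ now shows that $v-v_N$ is smaller than any prescribed power of $\eps$, uniformly for $y\geq-\eps^{-a}$, provided $N$ is large enough.

For an arbitrary $N\geq1$, we apply this with a large $N'$ in place of $N$ and estimate $v_{N'}-v_{N-1}$ by (\ref{termbound}). We obtain
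$$|u-\eps v_{N-1}|\leq C\eps^{-\delta}(\eps\omega)^{N+1},\qquad y\geq-\eps^{-a}.$$
Since $(\eps\omega)^2\asymp(t^{1/3}+x_-)/t$, this is (\ref{mainexp}). Theorem \ref{th1} is proved.

\subsection{The subleading term}
If $f$ is a polynomial in $\tau$ with coefficients in $\cP$ and $(\partial_\tau-1-A)f=0$, then Lemma \ref{modellemma}, applied to $e^{-\tau}f$, shows that $f$ is a constant multiple of $q'$. By (\ref{hierarchy}), this applies to $f=\partial_\tau w_1$. Thus $w_1=\lambda\tau q'+w_{10}$ for a constant $\lambda$, and
$$(A+1)w_{10}=\lambda q'-\gamma(q^4)'.$$
By Lemma \ref{recursionlemma}, $\ell$ vanishes on the range of $A+1$, and $\ell(q')=1/2$. Also $\ell((q^4)')=\kappa$. Hence $\lambda=2\kappa\gamma$.

There are nonlinearities satisfying (\ref{gassump}) with $\gamma\neq0$, so the last equation shows that $f_*$ exists. It is unique because the kernel of $A+1$ is spanned by $q'$ and $\ell(q')\neq0$. For the same reason, $w_{10}-\gamma f_*$ is a multiple of $q'$. Since $\tau=\frac13\ln t+\frac13\ln3$, we arrive at (\ref{u2}).

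Finally, $v\to q$ locally in $C^1$ and $q'<0$. So, on any fixed interval $|y|\leq M$, the equation $v(y,\tau)=q(0)$ has a unique solution for large $\tau$, and it equals $-\eps w_1(0,\tau)/q'(0)+o(\eps)$. Dividing by $\eps$ gives the statement about $x(t)$ and completes the proof of Theorem \ref{th2}.

\subsection{Dependence on the data}
Let $v$ and $v^*$ correspond to $u$ and $u^*$. By (\ref{vN}), $z:=v-v^*\in\cO_1$, and
$$z_\tau-Az=(\mathcal Mz)_y,\qquad\mathcal M:=\int_0^1g_\eps'(v^*+rz)dr-6q^2\in\cO_1.$$
Suppose $z\in\cO_\beta$ for an integer $\beta\geq1$. Then the right-hand side lies in $\cO_{\beta+1}$, and we can apply Lemma \ref{modellemma} with exponent $\beta+1$. The terms with $2n+1<\beta$ are absent because $z\in\cO_\beta$. So $z\in\cO_{\beta+1}$ if $\beta$ is even, while
$$z-c_ne^{-(2n+1)\tau}\cR^nq'\in\cO_{\beta+1}\qquad\text{if }\beta=2n+1.$$
Continuing until we meet a nonzero $c_n$, if there is one, we obtain part $(a)$ of Theorem \ref{th3}.

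The preceding arguments use the solutions only for large $t$, so $(a)$ also applies to translates of $u^*$. Locally uniformly in $y$,
$$u_x^*=\eps^2(q'+o(1)),\qquad u_t^*=-\eps^4\big((yq)'+o(1)\big),$$
and $(yq)'=q'''-6q^2q'=\cR q'$. Thus a suitable translation in $x$ makes the difference $o(\eps^2)$, which rules out $n=0$ in $(a)$. A suitable further translation in $t$ makes it $o(\eps^4)$, which rules out $n\leq1$. This proves part $(b)$.

\appendix
\section{Model problem for the Painlev\'e sector}\label{modelapp}
\subsection{The Hastings--McLeod solution}
Equation (\ref{PII}) has a unique solution $q$ with $q(y)\sim\operatorname{Ai}(y)$ as $y\to+\infty$. It is smooth on $\R$ and satisfies $q>0$ and $q'<0$ \cite{HM}. It decays with all its derivatives faster than any power as $y\to+\infty$, and for each $k\geq0$,
\begin{align}\label{qasymp}
\frac{d^k}{dy^k}\Big(q(y)-\sqrt{-y/2}\Big)=O(|y|^{-5/2-k}),\qquad y\to-\infty,
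\end{align}
see \cite{DZ1995,FIKN}. We write
$$V=y+6q^2,\qquad L=-\partial_y^2+V,\qquad\text{so that}\qquad A=\partial_yL.$$
By (\ref{qasymp}), $\partial_y^k(V+2y)=O(|y|^{-2-k})$ as $y\to-\infty$. Equation (\ref{PII}) gives
\begin{align}\label{Aq}
Lq'=-q,\qquad Aq'=-q',\qquad Aq=12q^2q'<0.
\end{align}

\subsection{The linearized equation}
\begin{lemma}[Weights]\label{weightlemma}
For each integer $m\geq1$, there is a smooth function $P=P_m$ with the following properties:
\begin{enumerate}[$(a)$]
\item $P\asymp\langle y_-\rangle^m\langle y_+\rangle^{-2}$, $-P'\asymp P/\jy$, and $|P''|\leq CP$.
\item $AP\leq-cP$ on $\R$, and $AP/P\to-2(m+1)$ as $y\to-\infty$.
\item If $f\in\cP$ and $f,f',f'',f'''$ are $O(|y|^{m/2-2})$ as $y\to-\infty$, then $\int_\R(fAf/P)\,dy\leq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a smooth $\zeta>0$ with $\zeta'<0$ which equals $|y|^m$ for $y\leq-2$ and $y^{-2}$ for $y\geq2$. Then $A\zeta/\zeta$ tends to $-2(m+1)$ at $-\infty$ and to $-1$ at $+\infty$. Let $P=q+\mu\zeta$ with $\mu>0$. Then $(a)$ is clear. By (\ref{Aq}), $AP\leq-\mu\zeta/2$ outside a compact interval that does not depend on $\mu$, and $AP<0$ on that interval if $\mu$ is small. This gives $(b)$. For $(c)$, write $f=P\eta$ and use (\ref{Jidentity}) to obtain
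$$2\int_\R\frac{fAf}{P}dy=\int_\R\big(3P'\eta'^2+(AP)\eta^2\big)dy\leq0.\qedhere$$
\end{proof}

\begin{lemma}[Division by the recursion operator]\label{recursionlemma}
The operators in (\ref{ARl}) have the following properties on $\cP$:
\begin{enumerate}[$(a)$]
\item $A\cR=\cR(A-2)$.
\item $\cR$ is injective, its range is $\ker\ell$, and $\ell(q')=1/2$. Thus there is a linear map $\cT:\cP\to\cP$ such that
\begin{align}\label{division}
f=2\ell(f)q'+\cR\cT f,\qquad f\in\cP.
\end{align}
\item The maps $\cR$, $\cT$, and $f\mapsto\ell(f)q'$ preserve each space $\cO_\alpha$.
\item $\ell A=-\ell$ and $\cT A=(A-2)\cT$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $f\in\cP$, put $\psi=\partial^{-1}(qf)$ and $Bf=f'-4q\psi$, so that $\cR=\partial_yB$. Since $Lq'=-q$,
$$\partial^{-1}(qAf)=qLf+q'f'-q''f+\psi.$$
Using this, $Lq'=-q$, and $V=y+6q^2$, we find that $L\cR f$ and $B(A-2)f$ are both equal to
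$$(Lf)''-4q^2Lf-(2+4qq')f'+4qq''f+4q\psi.$$
One differentiation gives $(a)$.

The equation $\cR\varphi=f$ in $\cP$ is equivalent to the system
$$\varphi'-4q\psi=\partial^{-1}f,\qquad\psi'=q\varphi,\qquad\varphi,\psi\in\cP.$$
In terms of $\varphi_\pm=\varphi\pm2\psi$, it reads $\varphi_\pm'=\pm2q\varphi_\pm+\partial^{-1}f$. The only solutions that decay at $+\infty$ are
$$\varphi_\pm(y)=-\int_y^\infty e^{\pm2(Q(y')-Q(y))}(\partial^{-1}f)(y')dy'.$$
So $\cR$ is injective. Both functions decay rapidly at $+\infty$. Since $Q$ is decreasing, $\varphi_+$ is polynomially bounded at $-\infty$. If $\ell(f)\neq0$, then $\varphi_-$ grows like $e^{2Q}$, that is, faster than any power. If $\ell(f)=0$, then
$$\varphi_-(y)=\int_{-\infty}^ye^{-2(Q(y')-Q(y))}(\partial^{-1}f)(y')dy'.$$
This is polynomially bounded, because $Q(y')-Q(y)\geq q(0)(y-y')$ for $y'\leq y\leq0$. The derivatives of $\varphi_\pm$ are controlled by the differential equations. Hence the range of $\cR$ is $\ker\ell$. Moreover, $\ell(q')=\int qe^{-2Q}dy=\frac12\int(e^{-2Q})'dy=\frac12$. This proves $(b)$.

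Each of the above bounds is linear in finitely many weighted supremum norms of $f$ and its derivatives, and the three maps commute with $\partial_\tau$. This gives $(c)$. Applying $A$ to (\ref{division}), we get $Af=-2\ell(f)q'+\cR(A-2)\cT f$, and $(d)$ follows from the uniqueness of the decomposition.
\end{proof}

\begin{lemma}[Model problem]\label{modellemma}
Let $\beta>0$. If $f\in\cO_0$ and $r:=f_\tau-Af\in\cO_\beta$, then there are constants $c_n$ such that
$$f-\sum_{0\leq n<(\beta-1)/2}c_ne^{-(2n+1)\tau}\cR^nq'\in\cO_\beta.$$
\end{lemma}
\begin{proof}
Choose an integer $N\geq\beta/2$. Iterating (\ref{division}), we obtain
$$f=\sum_{n=0}^{N-1}b_n(\tau)\cR^nq'+\cR^N\varphi,\qquad b_n=2\ell(\cT^nf),\qquad\varphi=\cT^Nf\in\cO_0.$$
By Lemma \ref{recursionlemma}$(d)$,
$$b_n'=-(2n+1)b_n+2\ell(\cT^nr),\qquad\varphi_\tau=(A-2N)\varphi+\cT^Nr.$$
The source terms in the equations for $b_n$, and all their derivatives, are $O(e^{-(\beta-\delta)\tau})$ for every $\delta>0$. The same is therefore true of $b_n$ if $2n+1\geq\beta$, and of $b_n-c_ne^{-(2n+1)\tau}$ for a suitable $c_n$ if $2n+1<\beta$.

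Given $\delta>0$, write $\|\varphi\|^2=\int\varphi^2/P_m\,dy$. For large $m$, Lemma \ref{weightlemma}$(c)$ applies to $\varphi$, and $\|\cT^Nr\|\leq Ce^{-(\beta-\delta)\tau}$. Thus
$$\frac12\frac{d}{d\tau}\|\varphi\|^2\leq-2N\|\varphi\|^2+Ce^{-(\beta-\delta)\tau}\|\varphi\|,$$
and so $\|\varphi\|\leq Ce^{-(\beta-\delta)\tau}$. By the criterion (\ref{criterion}), $\varphi\in\cO_\beta$. Hence $\cR^N\varphi\in\cO_\beta$.
\end{proof}

\begin{lemma}[Growth at $-\infty$]\label{growthlemma}
Let $j\geq1$ and $\mu\geq(j-2)/2$. If $f\in\cP$ and $(A+j)f\in\cP^\mu$, then $f\in\cP^\mu$.
\end{lemma}
\begin{proof}
Write $r=-y$; all estimates refer to $r\to\infty$. If $\varphi\in\cP$ and $L\varphi=O(r^a)$ for some $a\in\R$, then $\varphi=O(r^{a-1})$. Indeed, $V\sim2r$, so the maximum principle on a half-line $r\geq r_0$ gives $|\varphi|\leq Cr^{a-1}+\delta e^r$ for all $\delta>0$, with $C$ independent of $\delta$.

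Let $f_1=(A+j)f$. Suppose that $a\geq\mu$ and $f=O(r^{a+\delta})$ for all $\delta>0$; this holds if $a$ is large. For $k\geq1$,
$$Lf^{(k)}=(f_1-jf)^{(k-1)}-\sum_{i=1}^k\binom ki V^{(i)}f^{(k-i)},\qquad V^{(i)}=O(r^{1-i}).$$
By induction on $k$, the first paragraph gives $f\in\cP^a$. With $a'=\max(\mu,a-3)$, the equation $(A+j)f=f_1$ then implies
$$2rf_r+(2-j)f=O(r^{a'+\delta}),\qquad\text{that is,}\qquad(r^{1-j/2}f)_r=O(r^{a'-j/2+\delta}).$$
Since $a'-j/2\geq-1$, integration yields $f=O(r^{a'+\delta})$. So $a$ can be replaced by $a'$, and after finitely many steps we reach $a=\mu$.
\end{proof}\section{Existence and smoothing}\label{existapp}
This appendix adapts arguments of Kato \cite{Kato}. Let
$$G(u)=\int_0^u(u-r)g'(r)dr,\qquad K(u)=\int_0^urg'(r)dr,$$
so that $G'=g$. Since $g'\geq0$ increases away from the origin, we have $0\leq G\leq K$ and $|g|\leq C+K$. With $\mu=g(u)-u_{xx}$, smooth solutions of (\ref{gkdv}) satisfy
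\begin{align}\label{laws}
u_t=\mu_x,\qquad(u^2)_t=\big(u_x^2-2uu_{xx}+2K(u)\big)_x,\qquad\big(\tfrac12u_x^2+G(u)\big)_t=\big(u_x\mu_x+\tfrac12\mu^2\big)_x.
\end{align}
Fix a smooth function $\Psi$ with $\Psi=h$ for $x\leq-1$ and $\Psi=0$ for $x\geq1$.

\begin{lemma}[Global existence]\label{existlemma}
For admissible $u_0$, equation (\ref{gkdv}) has a unique solution with $u-\Psi\in C^\infty([0,\infty);H^k(\R))$ for all $k$. The solution and all its derivatives decay faster than any power as $x\to+\infty$, locally uniformly in $t$.
\end{lemma}
\begin{proof}
The classical energy method (see \cite{Kato}, and \cite{ILS} for step-like backgrounds) gives a unique local solution in this class, which can be continued as long as $\|u-\Psi\|_{H^2}$ stays bounded. We bound this norm on any bounded interval of existence. By (\ref{laws}),
\begin{align}\label{kato}
\frac{d}{dt}\int\phi u^2dx+\int\phi'\big(3u_x^2+2K(u)\big)dx=\int\phi'''u^2dx.
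\end{align}
Taking $\phi=(1+e^{-x})^{-1}$, we see that $\int_0^t\int_{-1}^1(|u|+|g(u)|)\,dx\,dt'$ is bounded. The quantity
$$H=\int_\R\Big\{\tfrac12(u-\Psi)^2+\tfrac12u_x^2+G(u)-G(\Psi)-g(\Psi)(u-\Psi)\Big\}dx$$
controls $\|u-\Psi\|_{H^1}$, because $G$ is convex. By (\ref{laws}), $H'$ is the sum of a constant and $\int(\Psi+g(\Psi))_x\mu\,dx$. Thus $|H'|\leq C+C\int_{-1}^1(|u|+|g(u)|)dx$, and so $\|u-\Psi\|_{H^1}$ and $\|u\|_{L^\infty}$ are bounded. Then
$$\frac{d}{dt}\int\Big(u_{xx}^2+\frac53g'(u)u_x^2\Big)dx=\int\Big(\frac53g'(u)g''(u)u_x^3-\frac1{12}g^{(4)}(u)u_x^5\Big)dx\leq C\big(1+\|u_{xx}\|_{L^2}^{3/2}\big),$$
which gives the $H^2$ bound.

Next apply (\ref{kato}) with $\phi=\phi_{3,n}/(1+\delta\phi_{3,n})$, which satisfies $|\phi'''|\leq C\phi$ uniformly in $\delta>0$, and let $\delta\to0$. This shows that $\int\phi_{3,n}u^2dx$ is locally bounded in $t$ for all $n$. The decay of $u$ and its derivatives follows by interpolation with the $H^k$ bounds and from the equation.
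\end{proof}

\begin{lemma}[Smoothing in similarity variables]\label{smoothlemma}
Let $u$ be as in Lemma \ref{existlemma}, and suppose that $\sup_{\tau\geq0}\int v^2\langle y_-\rangle^{-3}dy<\infty$. Then, for all $j,k,n$, there is an $m$ such that $\phi_{m,n}\partial_y^j\partial_\tau^kv$ is bounded for $\tau\geq0$.
\end{lemma}
\begin{proof}
We write $f\in\mathcal B_\infty$, respectively $f\in\mathcal B_2$, if for each $n$ there is an $m$ such that
$$\sup_{\tau\geq0}\int\phi_{m,n}f^2dy<\infty,\qquad\text{respectively}\qquad\sup_{\tau\geq0}\int_\tau^{\tau+1}\!\!\int\phi_{m,n}f^2dy\,d\tau'<\infty.$$
Below, $\phi=\phi_{m,n}$, so that $\phi'\asymp\phi/\jy$ and $|\phi'''|\leq C\phi$. By Lemma \ref{existlemma}, all integrals converge and are bounded for bounded $\tau$. We use the uniform Gronwall lemma: if $Z,f\geq0$ satisfy $Z'\leq CZ+f$ and have uniformly bounded integrals over unit intervals, then $Z$ is bounded. Setting $v^{(j)}=\partial_y^jv$, we prove by induction on $j$ that
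\begin{align}\label{induction}
v^{(j)}\in\mathcal B_\infty,\qquad v^{(j+1)}\in\mathcal B_2.
\end{align}

For $j=0$, equation (\ref{veq}) gives, with $K_\eps(v)=\eps^{-4}K(\eps v)$,
$$\frac{d}{d\tau}\int\phi v^2dy+\int\phi'\big(3v_y^2+2K_\eps(v)\big)dy=\int(\phi-y\phi'+\phi''')v^2dy.$$
Since $\phi-y\phi'+\phi'''\leq-\phi+C\langle y_-\rangle^{-3}$, the hypothesis yields (\ref{induction}) for $j=0$, and also $K_\eps(v)^{1/2}\in\mathcal B_2$.

For $j=1$, let $e=\frac12v_y^2+\eps^{-4}G(\eps v)$. Then $e^{1/2}\in\mathcal B_2$, because $G\leq K$. The last law in (\ref{laws}) gives
\begin{multline*}
\frac{d}{d\tau}\int\phi e\,dy+\int\phi'\Big(v_{yy}^2+g_\eps'(v)v_y^2+\tfrac12(g_\eps(v)-v_{yy})^2\Big)dy\\
=\int\Big((3\phi-y\phi')e+\tfrac12\phi'''v_y^2\Big)dy\leq C\int\phi e\,dy.
\end{multline*}
So (\ref{induction}) holds for $j=1$.

Let $j\geq2$ and assume (\ref{induction}) for smaller indices. By the Sobolev inequality on unit intervals, $v,\dots,v^{(j-2)}$ are pointwise bounded by a power of $\langle y_-\rangle$. Since $g_\eps(v)=v^3\tilde g_3(\eps v)$, where $\tilde g_3(u)=g(u)/u^3$ has polynomially bounded derivatives, the same is true of each $g_\eps^{(k)}(v)$. The chain rule then gives $\partial_y^jg_\eps(v)\in\mathcal B_2$. Indeed, each term has at most one factor of order greater than $j-2$, except for the term with $v_y^2$ when $j=2$. For that term we use $\|v_y^2\|_{L^2}\leq C\|v_y\|_{L^2}\|v_y\|_{H^1}$ on unit intervals. Differentiating (\ref{veq}) $j$ times, we find
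\begin{align*}
\frac{d}{d\tau}\int\phi(v^{(j)})^2dy+3\int\phi'(v^{(j+1)})^2dy&\leq C\int\phi(v^{(j)})^2dy-2\int(\phi v^{(j)})_y\,\partial_y^jg_\eps(v)dy\\
&\leq\int\phi'(v^{(j+1)})^2dy+C\int\phi\Big((v^{(j)})^2+\jy\big(\partial_y^jg_\eps(v)\big)^2\Big)dy.
\end{align*}
For each $n$, the last integral has uniformly bounded integrals over unit $\tau$-intervals if $m$ is large. This proves (\ref{induction}).

The Sobolev inequality now gives the assertion for $k=0$. For $k\geq1$, it follows by differentiating (\ref{veq}).
\end{proof}

\end{document}
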